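\documentclass[12pt]{article}
\usepackage[a4paper,foot=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\renewcommand\theenumi{\roman{enumi}}
\renewcommand\labelenumi{(\theenumi)}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\A{\mathbb A}
\newcommand\bbP{\mathbb P}
\newcommand\bbD{\mathbb D}
\newcommand\Gm{\mathbb G_m}
\newcommand\Fq{\F_q}
\newcommand\Ql{\Q_\ell}
\newcommand\calO{\mathcal O}
\newcommand\calF{\mathcal F}
\newcommand\calL{\mathcal L}
\newcommand\calV{\mathcal V}
\newcommand\calZ{\mathcal Z}
\newcommand\FD{\mathrm{FD}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
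\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}

\title{Cubic hypersurfaces and motives over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that Kimura's finiteness conjecture for smooth complex cubic hypersurfaces implies the conjecture for all smooth projective varieties over finite fields. We also show that every $\ell$-adic cohomology group of such a variety embeds, after a Tate twist, in the cohomology of a smooth cubic over a local field. This reduces the Riemann hypothesis and the semisimplicity of Frobenius to cubics.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth proper variety over a finite field $\Fq$. Scholl \cite{Sch} deduced the Riemann hypothesis for $X$ from the Riemann hypothesis for smooth hypersurfaces of all degrees. Katz \cite{Ka15} then found a short proof for hypersurfaces, and Zhang \cite{Zh} has recently removed the alterations from Scholl's argument and extended it to the weights of arbitrary varieties. What passes from hypersurfaces to $X$ in these papers is the size of the Frobenius eigenvalues, which Deligne had already determined. Here we carry across the Galois representation itself, and also a property of the Chow motive, so that the reduction applies to conjectures which are still open. Moreover we need only hypersurfaces of degree three. A smaller degree cannot serve, as the cohomology of a quadric is spanned by algebraic cycles.

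The result on Galois representations is unconditional (Theorem \ref{thm:real}). Let $K$ be a local or global field with a place whose residue field is $\Fq$, and let $I$ be the inertia group there. For every $i$ and all large $m$ there is a smooth cubic $Y/K$ of dimension $i+2m$ and a Frobenius-equivariant injection
\[
H^i(X)(-m)\hookrightarrow H^{i+2m}(Y)^I .
\]
The same holds for the cohomology with proper support of any quasi-projective $X$. In Scholl's theorem one may therefore restrict to cubics; it is even enough to count their points with error $O(q^{n/2+o(n)})$, for an infinite set of dimensions $n$ (Theorem \ref{thm:rh}). The semisimplicity of Frobenius over all finite fields becomes a statement about smooth cubics over $\Q$ (Corollary \ref{cor:ss}). For a smooth projective variety over a local field, we show that such an embedding into the cohomology of a cubic over the same field exists exactly when the weight-monodromy conjecture holds; in particular it always exists in equal characteristic (Theorem \ref{thm:wmc}).

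Our main result is the analogue of Scholl's theorem for Chow motives (Theorem \ref{thm:main}): \emph{if the motives of smooth cubics over $\C$, or over fields of characteristic $p$, are finite-dimensional in Kimura's sense \cite{Kim}, then so is the motive of every smooth projective variety over a finite field of characteristic $p$.} The closest earlier result is due to Ayoub \cite[\S5]{Ay}, from whom Scholl took the idea of deforming to hypersurfaces. It reduces the weaker property of Schur-finiteness, in characteristic zero, to hypersurfaces of all degrees. For cubics known to satisfy our hypothesis, see \cite{Lat}.

Both results rest on one construction. An affine complete intersection $U$ can be defined by quadrics $f_1,\dots,f_r$. The affine cubic $z^2-z=\sum y_jf_j(x)$ is then smooth, and the part of its cohomology on which $z\mapsto 1-z$ acts by $-1$ is that of $U$. This combines the Cayley trick with a familiar reduction of degree (compare \cite{BCW}); the same equation, with $f_j=x_j$, gives the motivic spheres of \cite{ADF}. We deform this cubic until its projective closure is smooth. The involution acts trivially on the cohomology at infinity, so nothing is lost there. For Galois representations we then use Artin vanishing and Deligne's weak Lefschetz theorem, in the way that Zhang does.

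For motives we specialise Kimura's relation from the cubic to $U$. Finite covers built from Frobenius extend the relation to more general affine varieties, and a second specialisation extends it to the complement of a fibre in a pencil on $X$. This gives finite-dimensionality of $X$ modulo terms coming from the fibre. To remove these terms we decompose the motive under Frobenius and choose the fibre by Deligne's gcd theorem, an idea borrowed from Katz and Messing \cite{KM}.

Two natural strengthenings remain unproved. We do not know whether $H^i(X)$ always occurs, up to twist, in a smooth hypersurface over a \emph{finite} field. Nor can we extend the conclusion of Theorem \ref{thm:main} to arbitrary ground fields, where there is no Frobenius.

\emph{Notation and conventions:} $\ell$ is a prime, invertible in every field and valuation ring considered. If $X$ is separated and of finite type over a field $k$, then $H^i(X)$ and $H^i_c(X)$ are the $\Ql$-cohomology groups of $X\otimes\bar k$, viewed as representations of the absolute Galois group $G_k$. A \emph{smooth cubic} is a smooth cubic hypersurface in a projective space. The letter $R$ denotes an excellent discrete valuation ring, with fraction field $K$, residue field $k$ and inertia group $I\subset G_K$. Local fields are non-archimedean, with finite residue field.

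\section{Affine cubics}
\label{sec:cubics}

By an \emph{affine complete intersection} over a field $k$ we mean a smooth $k$-scheme $U$, of pure dimension $d$, which can be defined by $r\ge1$ equations in $\A^{d+r}$. Introducing a variable $w$ and an equation $w=x_ax_b$ lowers the degree of any monomial divisible by $x_ax_b$. So we may arrange that all the equations have degree $\le2$, and we then say that $U$ is \emph{cut out by $r$ quadrics}. By adding variables $w$ with equations $w=0$, we see that this is possible for all large $r$.

If $k'/k$ is finite and separable, then $k'=k[w]/(g)$ for some polynomial $g$. An affine complete intersection over $k'$ is therefore also one over $k$, and its cohomology as a $k$-scheme is induced from $G_{k'}$.

Given any polynomials $f_1,\dots,f_r\in k[x_1,\dots,x_e]$, with $r\ge1$, let $Z(f)\subset\A^{e+r+1}$ be the hypersurface
\[
z^2-z=y_1f_1(x)+\dots+y_rf_r(x).
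\]
Write $\sigma$ for the involution $z\mapsto1-z$, and indicate its $(-1)$-eigenspaces by a minus sign.

\begin{lem}\label{lem:cayley}
$Z(f)$ is smooth of dimension $e+r$. If $X\subset\A^e$ is the scheme of zeros of the $f_j$, then $H_c^{i+2r}(Z(f))^-\simeq H^i_c(X)(-r)$ for all $i$.
\end{lem}

\begin{proof}
At a singular point all the $f_j$ would vanish. Then $z\in\{0,1\}$, and so $2z-1\ne0$, a contradiction. The part of $Z(f)$ over $X$ consists of two copies of $X\times\A^r$, exchanged by $\sigma$. The part over $X'=\A^e\setminus X$ is, via $(x,z)$, a bundle of affine spaces over $X'\times\A^1$. The trace map identifies its cohomology with proper support with a shift and twist of that of $X'$, so $\sigma$ acts trivially on it.
\end{proof}

\begin{lem}\label{lem:middle}
Let $X/k$ be quasi-projective, or smooth, separated and of finite type, and let $i\ge0$. For some $m\ge0$ there is an affine complete intersection $U/k$ of dimension $i+2m$ such that $H^i_c(X)(-m)$ is a quotient of $H_c^{i+2m}(U)$.
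\end{lem}

\begin{proof}
By the Jouanolou--Thomason lemma \cite[Prop.~4.4]{Wei}, some torsor under a vector bundle on $X$ is affine. So, changing $i$ by an even integer, we may assume that $X\subset\A^e$ is defined by $f_1,\dots,f_r$. We may take $e>i$ and, by repeating equations, $r\ge e-i$. Then $H^i_c(X)(-r)$ is a quotient of $H^{i+2r}_c(Z(f))$.

Let $Z$ be a smooth closed subscheme of an affine space over $\bar k$, of pure dimension $n$, and let $Z'$ be a general hyperplane section. Deligne's weak Lefschetz theorem (\cite[Cor.~A.5]{Ka93}; see also \cite[\S2]{Zh}) says that the Gysin map $H_c^{j-2}(Z')(-1)\to H^j_c(Z)$ is surjective for $j>n$. Apply it $i+r-e$ times, starting from $Z(f)$. We obtain a smooth affine hypersurface $U$ of dimension $2e-i$ over a finite separable extension $k'/k$, and a surjection of $G_{k'}$-modules $H_c^{2e-i}(U)\to H^i_c(X)(i-e)$. Now view $U$ as a $k$-scheme, and take $m=e-i$.
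\end{proof}

\begin{lem}\label{lem:lift}
Let $U$ be an affine complete intersection of dimension $d$ over the residue field of $R$, cut out by quadrics $f_1,\dots,f_r$, and put $n=d+2r$. Then $Z(f)$ lifts, together with $\sigma$, to a smooth affine $R$-scheme $\calZ$ such that:
\begin{enumerate}
\item $\calZ_K$ is the complement of a hyperplane section in a smooth cubic $Y/K$ of dimension $n$, and $\sigma$ extends to a linear involution of $Y$;
\item $H^*_c(\calZ_K)^-=H^*(Y)^-$.
\end{enumerate}
\end{lem}

\begin{proof}
Rename the variables $(x,y)$ as $u_1,\dots,u_n$. Let $W\in R[u]$ be a lift of $\sum y_jf_j$ of degree $\le3$, and define $\calZ$ by $z^2-z=W$. If $G(u_0,u)$ is the cubic form attached to $W$, then $Y$ has equation
\[
u_0z^2-u_0^2z=G(u_0,u).
\]
This is smooth at the point $u_0=u=0$. It is smooth at its other points at infinity if $G(0,u)=0$ is a smooth hypersurface in $\bbP^{n-1}_K$. Its affine part is smooth if $K$ has characteristic $2$, and otherwise if $\{4W+1=0\}$ is smooth. These conditions hold on a dense open set of polynomials over $K$, and the lifts $W$ are Zariski dense. So we can choose $W$ with $Y$ smooth. Then $\calZ$ is flat with smooth fibres, and $\sigma$ extends by $z\mapsto u_0-z$.

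The section $u_0=0$ of $Y$ is a cone, on which $\Gm$ acts by scaling $z$, and $\sigma$ acts as $-1\in\Gm$. Hence $\sigma$ is trivial on its cohomology, which gives (ii).
\end{proof}

\section{Specialisation}

Over a curve, the next lemma is a case of the degeneration lemma in \cite[\S2]{Zh}, which is attributed there to Katz and to Wan and Zhang.

\begin{lem}\label{lem:artin}
Let $\calZ$ be smooth and affine over $R$, of relative dimension $n$. There is an injection of $G_k$-modules $H^n_c(\calZ_k)\hookrightarrow H^n_c(\calZ_K)^I$, compatible with automorphisms of $\calZ/R$.
\end{lem}

\begin{proof}
Let $R'$ be the strict henselisation of $R$, with fraction field $K'$, and put $\Lambda=\Z/\ell^a$. Gabber's affine Lefschetz theorem \cite[Thm.~2.4]{Ill} gives $H^j_{\text{\'et}}(\calZ_{R'},\Lambda)=0$ for $j>n+1$. (If $R$ is a local ring of a curve, Artin's theorem suffices.) By the Gysin sequence, the residue map
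\[
H^{n+1}_{\text{\'et}}(\calZ_{K'},\Lambda)\to H^n_{\text{\'et}}(\calZ_{\bar k},\Lambda)(-1)
\]
is surjective. As $\calZ_{\bar K}$ has no cohomology in degrees $>n$, the source equals
\[
H^1\bigl(I,H^n_{\text{\'et}}(\calZ_{\bar K},\Lambda)\bigr)=H^n_{\text{\'et}}(\calZ_{\bar K},\Lambda)_I(-1).
\]
All these groups are finite. Pass to the limit over $a$ and apply Poincar\'e duality.
\end{proof}

We also need a version of Kisin's local constancy theorem \cite{Kis} at a point where the sheaf is not lisse.

\begin{lem}\label{lem:near}
Suppose $K$ is complete. Let $j\colon T\hookrightarrow\A^1_K$ be a dense open subscheme and $\calF$ a lisse $\Ql$-sheaf on $T$. For all small enough $\tau\in K^\times$ there is an injection of $G_K$-modules $(j_*\calF)_{\bar0}\hookrightarrow\calF_{\bar\tau}$.
\end{lem}

\begin{proof}
We may assume $0\notin T$. Choose a lattice $\calL\subset\calF$, and let $C$ be the completed algebraic closure of $K$. Let $T_a$ be the normalisation of $\A^1_C$ in the smallest Galois cover of $T_C$ which trivialises $\calL/\ell^a$. Then $T_a\to T_1$ is Galois of $\ell$-power degree. If $\bbD\subset\A^1_C$ is a small enough closed disc about $0$, then $\bbD\setminus0\subset T_C$, and the inverse image of $\bbD$ in $T_1$ is a disjoint union of closed discs, each with a single point over $0$. Fix such a $\bbD$.

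Let $\bbD_a$ be a connected component of the inverse image of $\bbD$ in $T_a$. It is a Galois cover of one of these discs, with group an $\ell$-group, branched over at most one point. If the inertia group there were a proper subgroup, it would lie in a normal subgroup of index $\ell$. The disc would then have a connected \'etale $\Z/\ell$-cover. This is impossible, since its Picard group is trivial and its units are $\ell$th powers. So $\bbD_a$ has only one point over $0$, and the stabiliser of $\bbD_a$ in the Galois group of $T_a/\A^1_C$ is the inertia group of that point.

It follows that every element of the stalk of $j_*(\calL/\ell^a)$ at $\bar 0$ extends uniquely to a section over $\bbD\setminus0$. For $\tau\in K^\times\cap\bbD$, evaluation of these sections at $\tau$ is injective and $G_K$-equivariant. As $\bbD$ does not depend on $a$, we may pass to the limit.
\end{proof}

\begin{prop}\label{prop:embed}
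Let $U$ be an affine complete intersection of dimension $d$, cut out by $r$ quadrics, and put $n=d+2r$.
\begin{enumerate}
\item If $U$ is defined over $k$, there is a smooth cubic $Y/K$ of dimension $n$ such that $H^d_c(U)(-r)$ embeds in $H^n(Y)^I$.
\item If $K$ is complete and $U$ is defined over $K$, there is a smooth cubic $Y/K$ of dimension $n$ such that $H^d_c(U)(-r)$ embeds in $H^n(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemmas \ref{lem:cayley}, \ref{lem:lift} and \ref{lem:artin}. For (ii), apply (i) to the ring $K[t]_{(t)}$. The resulting cubic over $K(t)$ spreads out to a smooth family $\pi$ over a dense open subscheme of $\A^1_K$. Apply Lemma \ref{lem:near} to $R^n\pi_*\Ql$, and let $Y$ be the fibre at $\tau$.
\end{proof}

\section{Frobenius and monodromy}

\begin{thm}\label{thm:real}
Let $X$ be quasi-projective, or smooth, separated and of finite type. Let $i\ge0$, let $m$ be sufficiently large, and put $n=i+2m$.
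\begin{enumerate}
\item If $X$ is defined over $k$, there is a smooth cubic $Y/K$ of dimension $n$ such that $H^i_c(X)(-m)$ is a subquotient of $H^n(Y)^I$. If $k$ is finite, it embeds in $H^n(Y)^I$.
\item If $K$ is complete and $X$ is defined over $K$, there is a smooth cubic $Y/K$ of dimension $n$ such that $H^i_c(X)(-m)$ is a subquotient of $H^n(Y)$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Lemma \ref{lem:middle} and Proposition \ref{prop:embed}. If $k$ is finite, with geometric Frobenius $F$, then the representations of $G_k$ form a full subcategory of the $\Ql[F]$-modules of finite length. A subquotient of such a module is isomorphic to a submodule, since $\Ql[F]$ is a principal ideal domain.
\end{proof}

No purity theorem has been used so far, and none is used in the following sharpening of Scholl's theorem.

\begin{thm}\label{thm:rh}
Assume that for each $\epsilon>0$ there are infinitely many $n$ such that every smooth cubic $Y$ of dimension $n$, over any finite field $\Fq$ of characteristic $p$, satisfies
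\[
\#Y(\F_{q^s})-\#\bbP^n(\F_{q^s})=O\bigl(q^{sn(1+\epsilon)/2}\bigr)\qquad(s\to\infty).
\]
Then the Riemann hypothesis holds for all smooth proper schemes over finite fields of characteristic $p$.
\end{thm}

\begin{proof}
Fix any isomorphism $\iota\colon\overline\Q_\ell\to\C$, and call $w(\alpha)=2\log_q|\iota\alpha|$ the weight of $\alpha$. By Poincar\'e duality it is enough to show that $H^i(X)$ has weights $\le i$. By Lemma \ref{lem:middle}, we need only show that $w(\alpha)\le d$ when $\alpha$ is an eigenvalue on $H^d_c(U)$, for an affine complete intersection $U/\Fq$ of dimension $d$, cut out by $r$ quadrics.

Take a large $n$ as in the hypothesis. Write $n=a(d+2r)+2b+3c$, where $b,c\ge0$ are bounded independently of $n$. The scheme
\[
U^a\times\{x=0\}^b\times\{xy=1\}^c
\]
has dimension $ad+c$ and is cut out by $ar+b+c$ quadrics. Since $H^1_c(\Gm)=\Ql$, the number $\alpha^a$ is an eigenvalue on its $H_c^{ad+c}$. Proposition \ref{prop:embed}(i), with $R=\Fq[t]_{(t)}$, gives a smooth cubic $Y/\Fq(t)$ of dimension $n$ such that $\alpha^aq^{ar+b+c}$ is an eigenvalue on $H^n(Y)^I$.

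By hypothesis and the trace formula, $H^n(Y)$ has weights $\le n(1+\epsilon)$ at every place where $Y$ reduces to a smooth cubic. Deligne's semicontinuity lemma (\cite[1.8.1]{Weil2}; see also \cite[\S3]{Zh}), which needs only the convergence of Euler products, gives the same bound on $H^n(Y)^I$. Hence $a(w(\alpha)+2r)\le n(1+\epsilon)$. Divide by $a$, let $n\to\infty$, and then let $\epsilon\to0$.
\end{proof}

From now on we use the results of \cite{Weil2} freely. Let $K$ be a local field, $X/K$ smooth and proper, and $V=H^i(X)$. A Frobenius element decomposes $V$ into pieces $V_j$ of weight $j$. By de Jong's theorem \cite[Thm.~6.5]{deJ} and the Rapoport--Zink spectral sequence \cite{RZ}, there is a finite separable extension $K'/K$, with residue field $k'$, whose inertia group acts unipotently on $V$, and such that for a Frobenius element of $G_{K'}$
\begin{equation}\label{eq:rz}
V_j\ \text{ is a subquotient of }\ H^j_c(T_j).
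\end{equation}
Here $T_j$ is a disjoint union of products of smooth projective $k'$-schemes with affine spaces, the affine spaces accounting for the Tate twists.

\begin{cor}\label{cor:ss}
For given primes $p\ne\ell$ the following are equivalent:
\begin{enumerate}
\item Frobenius acts semisimply on $H^*(X)$, for all smooth proper $X$ over finite fields of characteristic $p$;
\item the Frobenius at $p$ acts semisimply on the inertia invariants of $H^*(Y)$, for all smooth cubics $Y/\Q$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq:rz}, (i) implies (ii). Conversely, view $X$ as an $\F_p$-scheme and apply Theorem \ref{thm:real}(i) with $R=\Z_{(p)}$.
\end{proof}

Let $N$ be the logarithm of monodromy, which maps $V_j$ to $V_{j-2}$. Following \cite{Sch}, we call $V$ \emph{monodromy-pure of weight $w$} if $N^a\colon V_{w+a}\to V_{w-a}$ is bijective for all $a\ge0$. The weight-monodromy conjecture asserts this for $H^i(X)$, with $w=i$. It is known for all $X$ if $K$ has positive characteristic \cite{Weil2,Ito}, and for smooth hypersurfaces if $K$ has characteristic zero \cite[Thm.~9.6]{Sz}.

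\begin{thm}\label{thm:wmc}
Let $X$ be smooth and projective over a local field $K$. Then $H^i(X)$ is monodromy-pure of weight $i$ if and only if, for some $m$ and some smooth cubic $Y/K$ of dimension $n=i+2m$, the $G_K$-module $H^i(X)(-m)$ embeds in $H^n(Y)$.
\end{thm}

\begin{proof}
Put $V=H^i(X)$. Given an embedding, $N^a\colon V_{i+a}\to V_{i-a}$ is injective because $H^n(Y)$ is monodromy-pure. The two spaces have the same dimension, since $V\simeq V^\vee(-i)$ by hard Lefschetz.

Conversely, suppose $V$ is monodromy-pure, and let $B=\ker N$. Over $K'$, the representation $B$ is unramified and has weights $\le i$. By \eqref{eq:rz} it is a subquotient of $H^i_c(T)$, where $T=\bigsqcup_{j\le i}T_j\times\Gm^{i-j}$. Apply Lemmas \ref{lem:middle}, \ref{lem:cayley}, \ref{lem:lift} and \ref{lem:artin} over the integers of $K'$. As $k'$ is finite, they give a smooth affine hypersurface $Z/K'$, of dimension $d=i+2m_0$ say, and a $G_{K'}$-embedding $B(-m_0)\hookrightarrow H^d_c(Z)$. If we view $Z$ as a $K$-scheme, Frobenius reciprocity turns this into a $G_K$-embedding. Proposition \ref{prop:embed}(ii) then gives $B(-m)\hookrightarrow H^n(Y)$, for a smooth cubic $Y/K$ of dimension $n=i+2m$. The image lies in $\ker N$.

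Now let $H$ be any Weil--Deligne representation which is monodromy-pure of weight $n$, and let $P_a\subset H_{n+a}$ be the kernel of $N^{a+1}$. Then $H=\bigoplus_{0\le b\le a}N^bP_a$. Each summand is stable under the Weil group, and $N^a$ identifies $P_a$, up to twist, with the part of $\ker N$ of weight $n-a$. So an injection between the kernels of $N$ on two such representations extends to an injection between the representations. Apply this to $V(-m)$ and $H^n(Y)$.
\end{proof}

\section{Finite-dimensional motives}

Chow groups and motives have rational coefficients. We write $h(X)$ for the contravariant Chow motive of $X$, and $\rk M$ for the trace of the identity of $M$, which is the Euler characteristic of its cohomology. In this section $N$ denotes a positive integer. For $w\in\Z$ let
\[
e^w_N=\frac1{N!}\sum_{\tau\in S_N}\sgn(\tau)^{w+1}\tau .
\]
A Chow or numerical motive $M$ has \emph{parity $w$} if $e^w_N$ is zero on $M^{\otimes N}$ for some $N$. It is \emph{finite-dimensional} if it is the direct sum of a motive of parity $0$ and one of parity $1$. We use the following facts from \cite{Kim} and \cite[\S9]{AK}.
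\begin{itemize}
\item Parity and finite-dimensionality pass to direct sums, summands, duals and Tate twists. Motives of varieties of dimension $\le1$ are finite-dimensional.
\item A nonzero motive $M$ of parity $w$ has $(-1)^w\rk M>0$. Hence a finite-dimensional Chow motive with cohomology only in degrees $\equiv w\pmod2$ has parity $w$.
\item A numerically trivial endomorphism of a finite-dimensional Chow motive is nilpotent.
\end{itemize}
Rational Chow groups inject under extension of the ground field, so the parity of a Chow motive can be tested after such an extension.

We need a form of this condition for open varieties. Let $V$ have pure dimension $d$, and let $c\in CH(V\times V)$. Define $\rho_N(c)\in CH(V^N\times V^N)$ by applying $e^d_N$, through the second factor $V^N$, to the exterior product $c\times\dots\times c$. We say that $V$ \emph{satisfies Kimura's relation} if $\rho_N(\Delta_V)=0$ for some $N$. If $V$ has an involution $\sigma$, with graph $\Gamma_\sigma$, we put $\delta_V=\Delta_V-\Gamma_\sigma$. Applying $1-\sigma$ in each of the $2N$ coordinates takes $\rho_N(\Delta_V)$ to $2^N\rho_N(\delta_V)$, and $\rho_N(\delta_V)$ to $4^N\rho_N(\delta_V)$. If $V$ is a fibre of a flat $R$-scheme with involution, these classes are compatible with the specialisation maps of \cite[\S20.3]{Ful}.

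\begin{lem}\label{lem:boundary}
Let $B\simeq B_0\times\A^1$ be a closed subscheme of $V$ on which $\sigma$ acts by $(b,z)\mapsto(b,1-z)$. If $\rho_N(\delta_{V\setminus B})=0$, then $\rho_N(\delta_V)=0$.
\end{lem}

\begin{proof}
By the localisation sequence, $\rho_N(\delta_V)$ is a sum of classes, each coming from a subscheme of $V^{2N}$ on which one coordinate lies in $B$. By homotopy invariance, $\sigma$ acts trivially on $CH(B\times T)$ for every $T$. So applying $1-\sigma$ in all coordinates kills every term.
\end{proof}

Until the end of the paper we fix $p$ and make the following assumption:
\begin{quote}
$\FD(p)$: \emph{either all smooth cubics over $\C$, or all smooth cubics over fields of characteristic $p$, have finite-dimensional Chow motives.}
\end{quote}

\begin{prop}\label{prop:ci}
Every affine complete intersection $U$ over a field $k$ of characteristic $p$ satisfies Kimura's relation.
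\end{prop}

\begin{proof}
Let $U$ have dimension $d$ and be cut out by quadrics $f_1,\dots,f_r$. Let $R$ be a Cohen ring for $k$ in the first case of $\FD(p)$, and $k[t]_{(t)}$ in the second. Take $\calZ$ and $Y$ as in Lemma \ref{lem:lift}. The motive $h(Y)^-$ has cohomology only in degree $d+2r$. By $\FD(p)$ it has parity $d$; in the first case one descends $Y$ to a finitely generated field and embeds that field in $\C$. So $\rho_N(\delta_Y)=0$ for some $N$. Restricting to $\calZ_K$ and specialising, we get $\rho_N(\delta_{Z(f)})=0$.

Let $V\subset\A^{d+r}\times\A^1\times\bbP^r$ be the hypersurface
\[
y_0(z^2-z)=y_1f_1(x)+\dots+y_rf_r(x).
\]
It is smooth, because $z^2-z,f_1,\dots,f_r$ have independent differentials at their common zeros. It contains $Z(f)$ as the complement of $\{y_0=0\}$, and Lemma \ref{lem:boundary} gives $\rho_N(\delta_V)=0$.

Let $j$ be the inclusion of $E=U\times\{0\}\times\bbP^r$ in $V$, and $\pi\colon E\to U$ the projection. The normal bundle $\nu$ of $E$ is the kernel of a surjection $\calO^{r+1}\to\calO(1)$, so $\pi_*c_r(\nu)=(-1)^r[U]$. Also $E$ does not meet $\sigma E$. The excess intersection formula \cite[\S6.3]{Ful} therefore gives
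\[
(\pi\times\pi)_*(j\times j)^*\delta_V=(-1)^r\Delta_U .
\]
Apply $\pi_*j^*$ in all $2N$ coordinates to $\rho_N(\delta_V)$. Since $\dim V\equiv d\pmod 2$, we obtain $\rho_N(\Delta_U)=0$.
\end{proof}

A complete intersection has stably trivial tangent bundle, which the complement of a smooth ample divisor rarely does. The next lemma overcomes this. Call a smooth scheme \emph{split} if the class of its tangent bundle lies in the subring of $K_0$ generated by line bundles.

\begin{lem}\label{lem:cover}
Let $U$ be smooth, affine, split and of pure dimension $d$ over an infinite field of characteristic $p$. There is a finite flat morphism $U'\to U$, of constant positive degree, with $U'$ an affine complete intersection. Consequently $U$ satisfies Kimura's relation.
\end{lem}

\begin{proof}
Let $J\subset K_0(U)$ be the subgroup spanned by the classes $[L]-1$, for line bundles $L$. It is closed under products, $J^{d+1}=0$, and $[T_U]-d\in J$. The absolute Frobenius $\Phi$ satisfies $\Phi^*L=L^p$, so $\Phi^*$ acts on $J^j/J^{j+1}$ as $p^j$. Hence $\prod_{j=1}^d(\Phi^*-p^j)$ kills $J$, and
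\[
mJ\subset(1-\Phi^*)J,\qquad\text{where } m=\prod_{j=1}^d(p^j-1).
\]
Put $a=2m\cdot d!$. Then $m$ divides $\binom aj$ for $1\le j\le d$, so $[L^a]-1\in mJ$ for every $L$. Modulo $mJ$ we can write $d-[T_U]$ as a sum $\sum([L_j]-1)$, with repetitions allowed. As $U$ is affine, every element of $J$ is the class of a vector bundle minus its rank. So there is a vector bundle $E$ such that
\begin{equation}\label{eq:k0}
[T_U]+[E_1]-[E_2]=d,\qquad E_1=E\oplus\bigoplus_jL_j,\quad E_2=\Phi^*E\oplus\bigoplus_jL_j^a .
\end{equation}

Let $P$ be the total space of $E_1$. Raising the tautological section to the powers $p$ and $a$ gives a section $s_0$ of the pullback of $E_2$ to $P$. Let $s_1$ be a section which has degree $\le1$ on the fibres of $P\to U$, and let $U'$ be the scheme of zeros of $s_0+s_1$. Locally on $U$, in fibre coordinates $v_i$, it is defined by equations
\[
v_i^{b_i}+(\text{terms of degree}\le1)=0,\qquad b_i\in\{p,a\}.
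\]
So $U'$ is finite and flat over $U$, of degree $\prod b_i$. The functions of degree $\le1$ embed $P$ in an affine space, and $E_2$ is globally generated on $U$. A finite-dimensional space of sections $s_1$ therefore generates the $1$-jets at every geometric point of $P$. The $1$-jets which vanish without being transversal to the zero section have codimension $\dim P+1$, so $U'$ is smooth for general $s_1$. By \eqref{eq:k0}, its tangent bundle is then stably trivial.

That $U'$ is now a complete intersection is classical (compare \cite{MK}). Embed it in some $\A^e$, with ideal $\mathfrak a$. Then $\mathfrak a/\mathfrak a^2$ is stably free, and becomes free after increasing $e$. Lift a basis to $f_1,\dots,f_{e-d}\in\mathfrak a$. By Nakayama's lemma there is $g\in1+\mathfrak a$ with $g\mathfrak a\subset(f_1,\dots,f_{e-d})$. So $U'$ is defined in $\A^{e+1}$ by the $f_j$ and $gx_{e+1}-1$.

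Finally, $\rho_N(\Delta_{U'})$ pushes forward to a nonzero multiple of $\rho_N(\Delta_U)$, and Proposition \ref{prop:ci} applies.
\end{proof}

Let $X$ be smooth and projective of dimension $d\ge2$, over a field $k$ of characteristic $p$. By a \emph{pencil} on $X$ we mean a pencil of very ample divisors with smooth base locus $D_2$ of codimension two, together with a smooth member $D$, all defined over $k$. Blowing up $D_2$ gives $\lambda\colon\tilde X\to\bbP^1$, and we choose the coordinate so that $D=\lambda^{-1}(\infty)$.

\begin{prop}\label{prop:pencil}
If $X$ is split, then $V=\tilde X\setminus D$ satisfies Kimura's relation.
\end{prop}

\begin{proof}
Let $R=k[t]_{(t)}$, and let $\calV\subset V\times\A^1_R$ be the flat $R$-scheme
\[
z^2-z=t\lambda ,
\]
with its involution $\sigma$. Let $U\subset\calV_K$ be the inverse image of the affine scheme $X\setminus D$. If $p=2$ then $U$ is \'etale over $(X\setminus D)_K$. Otherwise it is a double cover branched along the fibre $\lambda=-1/4t$, which is smooth because it is generic. In both cases $U$ is smooth and affine. It is split, being defined by one equation in $(X\setminus D)\times\A^1_K$. By Lemma \ref{lem:cover} we have $\rho_N(\Delta_U)=0$ for some $N$, and hence $\rho_N(\delta_U)=0$.

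The complement of $U$ in $\calV_K$ is $D_2\times\A^1_K$, with coordinate $z$ on the second factor. So $\rho_N(\delta_{\calV_K})=0$ by Lemma \ref{lem:boundary}, and by specialisation $\rho_N(\delta_{\calV_k})=0$. But $\calV_k$ is the disjoint union of two copies of $V$, exchanged by $\sigma$. On either copy $\delta_{\calV_k}$ restricts to $\Delta_V$.
\end{proof}

The inclusion of $D$ in $\tilde X$ gives Gysin and restriction maps
\begin{equation}\label{eq:complex}
h(D)(-1)\xrightarrow{\ g\ }h(\tilde X)\xrightarrow{\ f\ }h(D),
\end{equation}
and $fg=0$ because a fibre has trivial normal bundle. By Proposition \ref{prop:pencil} and the localisation sequence, $\rho_N(\Delta_{\tilde X})$ is a sum of classes with one coordinate in $D$. In terms of endomorphisms of $h(\tilde X)^{\otimes N}$, this reads
\begin{equation}\label{eq:rel}
e^d_N=\sum_{j=1}^N(g_j\circ u_j+v_j\circ f_j)
\end{equation}
for some morphisms $u_j$ and $v_j$. Here $g_j$ and $f_j$ denote $g$ and $f$ acting in the $j$th tensor factor.

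\begin{lem}\label{lem:formal}
Let $A\xrightarrow{g}M\xrightarrow{f}B$ be Chow motives with $fg=0$, and suppose that an identity \eqref{eq:rel} holds on $M^{\otimes N}$.
\begin{enumerate}
\item If $\phi\in\End M$ satisfies $\phi g=0$ and $f\phi=0$, then $\phi$ is algebraic over $\Q$.
\item If $A$ and $B$ have parity $d$, then so does $M$.
\item Suppose that $A$ and $B$ have parity $d+1$, that $M$ has cohomology only in degrees $\equiv d+1\pmod2$, and that $\rk M=\rk A+\rk B$. Then $M\simeq A\oplus B$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We use Kimura's trace argument. Composing \eqref{eq:rel} on both sides with $\phi^{\otimes N}$ gives $e^d_N\circ\psi^{\otimes N}=0$, where $\psi=\phi^2$. Take the trace over the last $N-1$ factors. A permutation whose cycle through $1$ has length $c$ contributes a rational multiple of $\psi^c$, and all the $N$-cycles contribute the same nonzero multiple of $\psi^N$. So $\psi$ satisfies a polynomial of degree $N$.

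(ii) Drop the superscript $d$, and choose $b$ such that $e_b$ kills $A^{\otimes b}$ and $B^{\otimes b}$. On $M^{\otimes 2bN}$ we have $e_{2bN}=e_{2bN}\circ e_N^{\otimes2b}\circ e_{2bN}$. Expand the middle factor by \eqref{eq:rel}. Each term has either $g$ on its left in at least $b$ positions, or $f$ on its right in at least $b$ positions. Now $e_{2bN}$ is unchanged by multiplication by $e_b$ acting in these positions, while $e_b\circ g^{\otimes b}=0$ and $f^{\otimes b}\circ e_b=0$. Hence $e_{2bN}=0$.

(iii) Suppose $Q$ is a direct summand of $M$ whose inclusion $\iota$ and projection $\pi$ satisfy $f\iota=0$ and $\pi g=0$. Then $Q$ has parity $d$, by \eqref{eq:rel}. The same is true in the category of numerical motives, which is semisimple \cite{Jan}. Denoting images in that category by a bar, we deduce that $\ker\bar f/\im\bar g$ has parity $d$.

On the other hand $\bar M$ has parity $d+1$, because $e_b^{d+1}$ is zero on the cohomology of $M^{\otimes b}$ for large $b$. So $\ker\bar f/\im\bar g$ has both parities, and vanishes. The hypothesis on ranks now shows that $\ker\bar g\oplus\coker\bar f$ has rank zero. As it has parity $d+1$, it vanishes too.

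Thus $\bar g$ has a left inverse and $\bar f$ has a right inverse. Numerically trivial endomorphisms of $A$ and $B$ are nilpotent, so the same holds for $g$ and $f$. Since $fg=0$, we get $M\simeq A\oplus Q\oplus B$, where $g$ is the inclusion of $A$ and $f$ is the projection to $B$. Then $Q$ has parity $d$ and rank zero, so $Q=0$.
\end{proof}

We now take the ground field to be $\Fq$. The Frobenius $F$ is an automorphism of every Chow motive, and commutes with all morphisms \cite{Sou}. If it is algebraic over $\Q$ on $M$, then $M$ is a finite direct sum of primary components $M_\alpha$, indexed by algebraic numbers $\alpha\ne0$ up to conjugacy. This applies when $M$ is finite-dimensional. Indeed, some nonzero rational polynomial in $F$ kills the cohomology of $M$, and is therefore nilpotent.

The last ingredient is Deligne's gcd theorem, in the following form.

\begin{thm}[{\cite[Thm.~4.5.1]{Weil2}}]\label{thm:gcd}
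Let $X/\Fq$ be smooth, projective and geometrically connected, of dimension $d\ge2$, and let $\alpha\ne0$ be an algebraic number. For some $s\ge1$ there is a pencil on $X\otimes\F_{q^s}$ whose smooth member $D$ is such that $\alpha^s$ is not an eigenvalue of the Frobenius of $\F_{q^s}$ on $H^{d-1}(D)/H^{d-1}(X)$.
\end{thm}

The characteristic polynomial on this quotient has rational coefficients, so the conjugates of $\alpha^s$ are excluded as well.

\begin{thm}\label{thm:main}
Assume $\FD(p)$. Then the Chow motive of every smooth projective variety $X$ over a finite field of characteristic $p$ is finite-dimensional.
\end{thm}

\begin{proof}
We use induction on $d=\dim X$, and may assume $d\ge2$. It is enough to show that $F$ is algebraic on $h(X)$, and that each $h(X)_\alpha$ has a parity. Either assertion may be checked over an extension $\F_{q^s}$. For the second, $s$ may depend on $\alpha$, because $h(X)_\alpha\otimes\F_{q^s}$ is a summand of $h(X\otimes\F_{q^s})_{\alpha^s}$. In particular we may suppose $X$ geometrically connected.

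The bundle of complete flags in $T_X$ is split. After extending the ground field, cut it by very ample divisors to obtain a smooth geometrically connected $X'$ of dimension $d$. Then $X'$ is split and maps onto $X$, so $h(X)$ is a summand of $h(X')$. We may therefore suppose $X$ split.

Choose any pencil on $X$, again extending the field if necessary. By induction $h(D)$ is finite-dimensional, so there is a nonconstant $P\in\Q[T]$ such that $P(F)$ is zero on $h(D)$ and on $h(D)(-1)$. Apply Lemma \ref{lem:formal}(i) to \eqref{eq:complex}, with $\phi=P(F)$. It shows that $F$ is algebraic on
\[
h(\tilde X)=h(X)\oplus h(D_2)(-1).
\]
So for any pencil and any $\alpha$ we can take primary components in \eqref{eq:complex}:
\[
A=\bigl(h(D)(-1)\bigr)_\alpha,\qquad M=h(\tilde X)_\alpha,\qquad B=h(D)_\alpha .
\]
The projectors commute with $f$ and $g$, so \eqref{eq:rel} still holds on $M^{\otimes N}$. As $h(X)_\alpha$ is a summand of $M$, it remains to choose the pencil so that $M$ has a parity.

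Suppose first that $\alpha$ is either not a Weil number, or is one of weight $\equiv d\pmod2$. By the Riemann hypothesis, the finite-dimensional motives $A$ and $B$ have cohomology only in degrees $\equiv d\pmod 2$. So they have parity $d$, and by Lemma \ref{lem:formal}(ii) so does $M$.

Suppose instead that $\alpha$ has weight $w\equiv d+1\pmod2$. Duality and a Tate twist exchange $h(X)_\alpha$ and $h(X)_{q^d/\alpha}$, so we may assume $w\le d-1$. Choose the pencil by Theorem \ref{thm:gcd}, and replace $q$ and $\alpha$ by $q^s$ and $\alpha^s$. The motives $A$, $M$ and $B$ have cohomology only in degree $w$, so $A$ and $B$ have parity $d+1$. Since $w-2<\dim D_2$, weak Lefschetz gives $H^{w-2}(D)\simeq H^{w-2}(D_2)$. Also $H^w(X)_\alpha\simeq H^w(D)_\alpha$, by weak Lefschetz if $w<d-1$ and by the choice of $D$ if $w=d-1$. Therefore $\rk M=\rk A+\rk B$. By Lemma \ref{lem:formal}(iii), $M$ is isomorphic to $A\oplus B$, and so has parity $d+1$.
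\end{proof}

\end{document}
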